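\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\HG}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\CL}{\mathrm{C}}
\newcommand{\Sin}{S_{\mathrm{in}}}
\newcommand{\Sout}{S_{\mathrm{out}}}
\newcommand{\bisim}[2]{\simeq^{#1}_{#2}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{titlepage}

\title{Bounded bisimulations for Weisfeiler--Leman lower bounds on graphs
that survive an increase in dimension}
\author{Claude}
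\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
The $k$-dimensional Weisfeiler--Leman algorithm can need $n^{\Omega(k)}$
rounds to distinguish two graphs with $n$ vertices. Grohe, Lichter, Neuen and
Schweitzer asked whether the number of rounds can stay large when the
dimension is increased. We show that it can. For every $k\geq 2$ and
$0<\varepsilon\leq 1/2$, there are graphs that are distinguished in dimension
$k$, but need more than $n^{(1-\varepsilon)k/4}$ rounds in every dimension up
to $n^{\varepsilon/25}$. For large $k$ and small $\varepsilon$, the exponent
is optimal up to a factor of about two. The construction also gives 3-CNF
formulas with resolution refutations of width $3k$ that need depth
$n^{\Omega(k)}$ even at polynomial width, where $n$ is the size of the
formula. By a known lifting theorem, for every constant $C$ there are
functions of $N$ inputs with monotone circuits of polynomial size, all of
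whose monotone circuits of depth $N^C$ have size $2^{N^{\Omega(1)}}$.

\bigskip \textbf{Keywords:} indistinguishability, bisimulation,
finite-variable logic, Weisfeiler--Leman algorithm, resolution, supercritical
trade-off
\end{abstract}

\end{titlepage}

\section{Introduction}

A first-order sentence that distinguishes two finite graphs spends two
resources: variables and quantifier rank. When counting quantifiers are
allowed, these correspond to the dimension and the number of rounds of the
Weisfeiler--Leman algorithm, a basic tool in graph isomorphism testing
\cite{CFI}. We write $k$-WL for the algorithm in dimension $k$; it corresponds
to $k+1$ variables. This paper studies how far the first resource can be
traded for the second.

A few extra variables often help a great deal. On graphs of bounded treewidth,
multiplying the dimension by a constant brings the number of rounds down to
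$O(\log n)$, where $n$ is the number of vertices \cite{GV}. The same happens
on the graphs with which F\"urer proved a linear lower bound for $k$-WL
\cite{Furer}. For arbitrary graphs and fixed $k \geq 2$, D\"oring and Neuen
\cite{DN} showed that $k$-WL stops after $O(n^{k-1})$ rounds. Here too extra
variables improve the bound. Grohe, Lichter and Neuen \cite{GLN} proved that
structures distinguished with $k+1$ variables are distinguished with
$\lceil 3(k+1)/2\rceil$ variables at rank
\begin{equation}\label{equpper}
O(n^{\lfloor k/2\rfloor+1}\log n).
\end{equation}
Could enough variables bring the exponent down to a constant independent of
$k$?

For structures with relations of arity $k$ the answer is no. Berkholz and
Nordstr\"om \cite{BN} proved a lower bound of $n^{\Omega(k/\log k)}$ by means
of Razborov's hardness condensation \cite{Razborov}. It was improved in
\cite{GLN} to $n^{\Omega(k)}$, in every dimension up to a small power of $n$.
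These structures, however, have more tuples than the number of rounds they
force, so encoding them as graphs loses the bound.

For graphs, the first superlinear lower bound is due to Grohe, Lichter, Neuen
and Schweitzer \cite{GLNS}. They showed that $k$-WL can need
$\Omega(n^{k/2})$ rounds, and asked in their conclusion whether the number of
rounds can be kept large as the dimension increases. De Rezende, Fleming,
Janett, Nordstr\"om and Pang \cite{RFJNP} gave a partial answer: for
$1\leq c\leq k-1$, there are graphs distinguished by $k$-WL on which
$(k+c-1)$-WL needs $\Omega(n^{k/(c+1)})$ rounds. This exponent has fallen to
one before the dimension has doubled. We know of no earlier superlinear bound
for graphs in dimension $2k$ or more.

We answer the question affirmatively. There are simple uncolored graphs,
distinguished with $k+1$ variables, for which every distinguishing sentence
with $d$ variables has rank greater than
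\[
\left(\frac{n}{(d\log n)^{24}}\right)^{k/4}.
\]
The exponent does not depend on $d$, and $d$ may be a fixed power of $n$. The
bound overtakes that of \cite{RFJNP} from dimension $k+3$ on.
By~\eqref{equpper}, the exponent cannot be raised beyond $k/2+1$. We do not
determine its exact value.

Our bisimulations resemble the degree-bounded bisimulations that Fletcher,
Gyssens, Leinders, Van den Bussche, Van Gucht and Vansummeren \cite{FGL} used
to characterize indistinguishability in fragments of the calculus of
relations. Such a bisimulation is a decreasing sequence
$Z_0\supseteq Z_1\supseteq\cdots$ in which each level is matched into the
preceding one. The obligations at a level concern only what an expression of
that degree can reach. Their paper stays within three variables and does not
consider trade-offs. Our bisimulations use Hella's
bijections \cite{Hella}. Where they have paths of bounded length, we have
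a linear space that contains all equations reachable at a given rank.

Several ingredients are borrowed. Our graphs encode parity equations in
the manner of Cai, F\"urer and Immerman \cite{CFI}, and they reuse gadgets as
in \cite{GLNS}. We represent many quantities by an expanding family of short
sums, as in \cite{Razborov,BN}, and the use of expansion against bounded width
goes back to Ben-Sasson and Wigderson \cite{BW}. Simulating a machine by
several automata that read a common word is an idea of Kozen \cite{Kozen}.
Two things are new. One is a gadget that forces such automata to read the same
word, even when there are many more variables than automata. The other is a
counter for which adding configurations yields no shortcut.

The problem also has a motivation in proof complexity. A trade-off is called
\emph{supercritical} when restricting one measure pushes another beyond its
worst-case upper bound \cite{Razborov,FPR}. The first depth bounds of this
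kind that exceed the size of the input are due to de Rezende et al.\
\cite{RFJNP} and to G\"o\"os, Maystre, Risse and Sokolov \cite{GMRS}. For
functions with monotone circuits of polynomial size, the depth bounds of
\cite{RFJNP} tolerate a polynomial increase in size. Those of \cite{GMRS}
tolerate exponential size, but start from circuits of quasipolynomial size.
Our construction starts from polynomial size and tolerates exponential size,
for any fixed polynomial bound on the depth.

\paragraph{Summary}
Section~\ref{secfragments} fixes the logics and states the main theorem.
Section~\ref{sectokens} introduces token systems and their barriers.
Section~\ref{secbisim} turns a barrier into a bisimulation between two graphs,
and Section~\ref{seccounter} constructs a small token system with a long
barrier. Section~\ref{sectradeoffs} derives the trade-offs for graphs,
resolution and monotone circuits. Section~\ref{secconclusion} lists what
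remains open.

\section{Finite-variable fragments and indistinguishability}
\label{secfragments}

Graphs are finite, simple and undirected. In a \emph{colored} graph, the
vertices are partitioned into nonempty classes, each named by a unary
predicate. Logarithms have base two, and $[n]=\{1,\dots,n\}$.

\subsection{Variables, rank and rounds}

We denote by $\FO^d$ the fragment of first-order logic with $d$ reusable
variables, and by $\CL^d$ its extension with the quantifiers
$\exists^{\geq c}$. The \emph{rank} of a formula is the nesting depth of its
quantifiers.

We need two standard facts. The first concerns the $d$-pebble game. In each
round, Spoiler places or moves one of $d$ pebbles in one of two graphs, and
Duplicator places the matching pebble in the other graph. Spoiler wins once
the pebbled pairs fail to form a partial isomorphism. If he can force a win,
then a sentence of $\FO^d$ distinguishes the graphs \cite{Immerman}. The
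second fact is all we use about the Weisfeiler--Leman algorithm.

\begin{proposition}[\cite{CFI}; see also \cite{GLN}]\label{propwl}
Let $k\geq 2$. If a sentence of $\CL^{k+1}$ distinguishes two graphs, then so
does $k$-WL. If $k$-WL distinguishes them after $r$ rounds, then so does a
sentence of $\CL^{k+1}$ of rank at most $r+k$.
\end{proposition}

Our goal is the following.

\begin{theorem}[Main Theorem]\label{main}
For every $k\geq 2$ there is an $n_0$ such that the following holds for all
$n\geq n_0$ and all $d>k$ with $(d\log n)^{24}\leq n$. There are two uncolored
graphs with $n$ vertices that are distinguished by a sentence of $\FO^{k+1}$,
but by no sentence of $\CL^d$ of rank at most
\begin{equation}\label{eqmain}
\left(\frac{n}{(d\log n)^{24}}\right)^{\lceil k/2\rceil/2}.
\end{equation}
\end{theorem}

\subsection{Bounded bisimulations}

\begin{definition}
A \emph{$(d,r)$-bisimulation} from a colored graph $\G$ to a colored graph
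$\HG$ is a sequence $Z_0\supseteq\dots\supseteq Z_r$ of sets of partial
isomorphisms from $\G$ to $\HG$, each of size at most $d$, with the following
properties.
\begin{description}
\item[Restriction] Every restriction of an element of $Z_i$ belongs to $Z_i$.
\item[Forth and Back] If $i>0$ and $\theta\in Z_i$ has size less than $d$,
then there is a bijection $\beta$ from the vertices of $\G$ to those of $\HG$
such that $\theta\cup\{(v,\beta(v))\}\in Z_{i-1}$ for every vertex $v$.
\end{description}
We write $\G\bisim dr\HG$ if there is such a sequence with
$\emptyset\in Z_r$.
\end{definition}

\begin{lemma}[Invariance \cite{Hella}]\label{invariance}
If $\G\bisim dr\HG$, then $\G$ and $\HG$ satisfy the same sentences of $\CL^d$
of rank at most $r$.
\end{lemma}
\begin{proof}
We show by induction on $\varphi$ that every $\theta\in Z_i$ preserves the
truth value of $\varphi$, provided that $\varphi$ has rank at most $i$ and its
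free variables take values in the domain of $\theta$. Atoms and connectives
are immediate. A formula $\exists^{\geq c}x\,\psi$ has fewer than $d$ free
variables. Restrict $\theta$ to their values, and take the bijection $\beta$
given by Forth and Back. By induction, $\beta$ maps the witnesses for $\psi$
in $\G$ onto those in $\HG$.
\end{proof}

A routine encoding allows us to work with colored graphs.

\begin{lemma}\label{uncolor}
Let $k\geq 2$, and let $\G$ and $\HG$ be colored graphs with $n'$ vertices and
the same $c\geq 2$ colors. Suppose that $\FO^{k+1}$ distinguishes them and
that $\G\bisim dr\HG$. Then for every $n\geq 2n'+4$ there are uncolored graphs
with $n$ vertices that have the same two properties.
\end{lemma}
\begin{proof}
In both graphs, add a path on a new set $A=\{a_0,\dots,a_c\}$, and join $a_j$
to all vertices of color $j$, for $j\in[c]$. Add one vertex joined to all old
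vertices. Add a vertex $h$ joined to $A$ and to a further new vertex $h'$. Pad
with isolated vertices, and forget the colors.

Now $h'$ is the only vertex of degree one, $h$ is its neighbor, and $A$
consists of the other neighbors of $h$. The vertex $a_0$ is the only member of
$A$ without a neighbor outside $A\cup\{h\}$, and $a_{j+1}$ is the neighbor of
$a_j$ in $A\setminus\{a_0,\dots,a_j\}$. Color $j$ consists of the neighbors of
$a_j$ outside $A\cup\{h\}$. Hence each color has an $\FO^3$ definition that is
valid in both graphs. We substitute these definitions in the distinguishing
sentence and relativize it to the old vertices.

For the bisimulation, extend the elements of each $Z_i$ by the identity on
sets of new vertices, up to total size $d$. Extend each $\beta$ by the
identity as well.
\end{proof}

\section{An approach through token systems}\label{sectokens}

We first isolate the combinatorial content of the lower bound. Subsets of a
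finite set are identified with vectors over $\FF_2$, so that $+$ denotes
symmetric difference.

\begin{definition}
A \emph{token system} consists of a finite set $Q$ of states, a finite
alphabet $\Sigma$, a partial map $(q,\lambda)\mapsto q\lambda$ from
$Q\times\Sigma$ to $Q$, and two distinct sets $\Sin,\Sout\subseteq Q$. A
\emph{transition} is a pair $(q,\lambda)$ for which $q\lambda$ is defined. A
letter $\lambda$ is \emph{enabled} on $S\subseteq Q$ if $q\lambda$ is defined
for all $q\in S$. In that case we put
\[
S\lambda=\sum_{q\in S}\{q\lambda\}.
\]
A \emph{run of width $\kappa$} is a sequence of $\kappa$-element sets that
starts with $\Sin$ and ends with $\Sout$, in which each set is obtained from
its predecessor by applying an enabled letter.
\end{definition}

The sets on which $\lambda$ is enabled form a subspace, and
$S\mapsto S\lambda$ is linear on that subspace.

A run of width $\kappa$ will give a distinguishing sentence with $\kappa+1$
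variables. With more variables one can also add sets, as long as they stay
small. The next notion certifies that such additions do not lead to $\Sout$
quickly.

\begin{definition}
A \emph{$(D,T)$-barrier} is a sequence $\K_0\subseteq\dots\subseteq\K_T$ of
families of subsets of $Q$ with the following properties.
\begin{description}
\item[Ends] We have $\emptyset,\Sin\in\K_0$ and $\Sout\notin\K_T$.
\item[Sums] If $S,S'\in\K_r$ and $|S\cup S'|\leq D$, then $S+S'\in\K_r$.
\item[Letters] If $r<T$ and $\lambda$ is enabled on $S\in\K_r$, then
$S\lambda\in\K_{r+1}$.
\end{description}
\end{definition}

\subsection{Two examples}

A long run does not by itself give a long barrier. There are two obstacles.

\begin{example}\label{exsums}
Take four cycles of pairwise coprime lengths $\ell_1,\dots,\ell_4$, all close
to $N$, and one letter that rotates them. Start with one token on each cycle,
and let $C_t$ be the set reached after $t$ steps. There are about $N^4$
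different sets $C_t$. However, for $u=\ell_1\ell_2$ and $v=\ell_3\ell_4$ we
have
\[
C_{t+u+v}=C_t+C_{t+u}+C_{t+v}.
\]
So if $D\geq 8$, then $\K_{u+v}$ must already contain every $C_t$.
\end{example}

\begin{example}\label{exletters}
Suppose that two sets $C$ and $C'$ of a run share a state $q$, and that $q$ is
the only state of $C\cup C'$ on which $\lambda$ is undefined. Then $\lambda$
is enabled on $C+C'$, although it is enabled on neither $C$ nor $C'$. A
barrier must then accommodate $(C+C')\lambda$, which need not be a sum of sets
from the run.
\end{example}

\section{Barriers and bisimilarity}\label{secbisim}

Throughout this section we fix a token system with a run of width $\kappa$,
and a number $d\geq 2$. We denote the set of transitions by $\Delta$.

\subsection{Definition of the graphs}

Let $g=\lceil\log|\Sigma|\rceil+2$, let $p$ be a prime with $dg<p\leq 2dg$,
and let $W=\FF_p\times\FF_p$. We call the pairs $(\lambda,j)\in\Sigma\times W$
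\emph{types}. Since $p^g\geq|\Sigma|p^2$, we can assign to the types distinct
polynomials over $\FF_p$ of degree less than $g$. Let
$B(\lambda,j)\subseteq W$ be the graph of the polynomial assigned to
$(\lambda,j)$. Each of these sets has $p$ elements, and any two of them share
at most $g-1$. This is the cover-free family of Kautz and Singleton \cite{KS}.
We fix an enumeration of each $B(\lambda,j)$, and an element $j_0\in W$.

Let $M=\FF_2^{W\times Q}$. For $B\subseteq W$ and $S\subseteq Q$, we write
$B\otimes S$ for the vector $B\times S$ of $M$, omitting the braces around
singletons. \emph{Row $j$} of a vector $v\in M$ is the set
$\{q\mid (j,q)\in v\}$.

We introduce four kinds of \emph{cells}. Each cell $u$ has a subspace
$V_u\subseteq M$ and a \emph{constraint vector} $\alpha_u\in V_u$. In the
first two kinds, $(q,\lambda)$ ranges over $\Delta$ and $j$ over $W$. There we
write $b_1,\dots,b_p$ for the enumeration of $B(\lambda,j)$, and
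$B^s=\{b_1,\dots,b_s\}$.
\begin{description}
\item[Sum cells] For $s\in[p]$, the cell $(q,\lambda,j,s)$ has the space
spanned by $B^{s-1}\otimes q$ and $b_s\otimes q$. Its constraint vector is
zero.
\item[Link cells] The cell $(q,\lambda,j)$ has the space spanned by
$B(\lambda,j)\otimes q$ and $j\otimes q\lambda$. Its constraint vector is the
sum of these two vectors.
\item[Source cells] For $j\in W$, the cell $j$ has the space spanned by the
$j\otimes q$ with $q\in\Sin$. Its constraint vector is $j\otimes\Sin$.
\item[Target cell] This single cell has the space spanned by the
$j_0\otimes q$ with $q\in\Sout$. Its constraint vector is
$\omega=j_0\otimes\Sout$.
\end{description}
The link cell $(q,\lambda,j)$ and the $p$ sum cells $(q,\lambda,j,s)$ together
form the \emph{chain} $(q,\lambda,j)$, which has type $(\lambda,j)$. The
\emph{index} of a cell is the element $j$ in its description, or $j_0$ for the
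target cell.

\begin{definition}
The colored graph $\G$ has as vertices the pairs $(u,f)$, where $u$ is a cell
and $f\colon V_u\to\FF_2$ is a linear map with $f(\alpha_u)=0$. The color of
$(u,f)$ is $u$. Two vertices $(u,f)$ and $(u',f')$ are adjacent if $u\neq u'$
and $f$ agrees with $f'$ on $V_u\cap V_{u'}$.

The colored graph $\HG$ is defined in the same way, except that at the target
cell we require $f(\omega)=1$.
\end{definition}

There are $|\Delta|p^2(p+1)+p^2+1$ cells, and each space $V_u$ has dimension
at most $\max(2,\kappa)$. The two graphs have the same number of vertices. For
fixed $\kappa$, this number is
\begin{equation}\label{eqsize}
O\bigl(|\Delta|\,d^3\log^3(2|\Sigma|)\bigr).
\end{equation}

\subsection{Transfer theorem}

\begin{theorem}[Transfer Theorem]\label{transfer}
The graphs $\G$ and $\HG$ are distinguished in $\FO^{\kappa+1}$. If the token
system has a $(2d+2\kappa,T)$-barrier, then $\G\bisim dT\HG$.
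\end{theorem}

For the first statement, Spoiler follows the run backwards.

\begin{lemma}\label{spoiler}
Spoiler wins the $(\kappa+1)$-pebble game on $\G$ and $\HG$.
\end{lemma}
\begin{proof}
Spoiler plays only on vertices $(u,0)$ of $\G$, and we say that he pebbles the
cell $u$. Any two such vertices are equal or adjacent. So, as long as
Duplicator has not lost, her answers are linear maps on the spaces of the
pebbled cells, and they agree on all pairwise intersections. We may therefore
speak of the \emph{value} of a vector that lies in the space of a pebbled
cell.

Let $\{q_1,\dots,q_\kappa\}$ be a set of the run, and let $B\subseteq W$. We
say that Spoiler \emph{holds $B$} at this set if $\kappa$ pebbles lie on cells
$u_1,\dots,u_\kappa$ with $B\otimes q_i\in V_{u_i}$, and the values of the
vectors $B\otimes q_i$ sum to $1$. He can then replace $u_i$ by any other cell
whose space contains $B\otimes q_i$. He places his spare pebble there before
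releasing $u_i$, so the value of $B\otimes q_i$ is preserved.

Spoiler first pebbles the target cell. He then pebbles the $\kappa$ link cells
of index $j_0$ for the transitions used in the last step of the run. Since
$\omega$ has value $1$, he now holds $\{j_0\}$ at $\Sout$.

Suppose that he holds a singleton $\{j\}$ at
$\{q_1\lambda,\dots,q_\kappa\lambda\}$, where $\{q_1,\dots,q_\kappa\}$ is the
preceding set of the run. He moves to the link cells $(q_i,\lambda,j)$. By
their constraints, he then holds $B^p=B(\lambda,j)$ at
$\{q_1,\dots,q_\kappa\}$. Whenever he holds $B^s$ there, with $s\geq 1$, he
moves to the sum cells $(q_i,\lambda,j,s)$. By linearity he then holds
$B^{s-1}$ or $\{b_s\}$. He cannot hold $B^0=\emptyset$, so he eventually holds
a singleton at $\{q_1,\dots,q_\kappa\}$.

Repeating this, he comes to hold some $\{j\}$ at $\Sin$. He puts the spare
pebble on the source cell $j$. Its constraint requires the values of the
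$j\otimes q$ with $q\in\Sin$ to sum to $0$, so Duplicator loses.
\end{proof}

For the rest of the section, let $\K_0,\dots,\K_T$ be a
$(2d+2\kappa,T)$-barrier. Let $P$ be a set of at most $d$ cells. We say that
$P$ \emph{touches} a chain if it contains one of the cells of that chain. We
associate the following objects with $P$.
\begin{itemize}
\item
$V_P$ is the space spanned by $\omega$ and all $V_u$ with $u\in P$.
\item
$\supp(P)$ consists of $\Sin\cup\Sout$ and the states $q$ and $q\lambda$ of
all chains $(q,\lambda,j)$ touched by $P$. It has at most $2d+2\kappa$
elements.
\item
$A(P)$ is the space spanned by the constraint vectors of the link cells of all
chains touched by $P$.
\item
$K_r(P)$ is the set of vectors all of whose rows belong to $\K_r$ and are
contained in $\supp(P)$. By the Sums property, it is a subspace of $M$.
\item
$N_r(P)=K_r(P)+A(P)$.
\end{itemize}
The space $N_r(P)$ grows with both $r$ and $P$. The central point is that
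removing cells from $P$ costs only one level.

\begin{lemma}[Elimination]\label{elimination}
If $P\subseteq P'$, $|P'|\leq d$ and $r<T$, then
\[
V_P\cap N_r(P')\subseteq N_{r+1}(P).
\]
\end{lemma}
\begin{proof}
For a type $\tau=(\lambda,j)$ and a set $X$ on which $\lambda$ is enabled, put
\[
\alpha_\tau(X)=B(\tau)\otimes X+j\otimes X\lambda .
\]
This expression is linear in $X$. Let $Q_\tau$ be the set of states $q$ for
which $P$ touches the chain $(q,\lambda,j)$, and define $Q'_\tau$ likewise
from $P'$. Then $Q_\tau\subseteq Q'_\tau$, and $\lambda$ is enabled on
$Q'_\tau$. Let $I$ be the set of types $\tau$ with $Q'_\tau\neq\emptyset$, so
that $|I|\leq d$.

Let $v\in V_P\cap N_r(P')$. We can write
\begin{equation}\label{eqdecomp}
v=w+\sum_{\tau\in I}\alpha_\tau(X'_\tau)
\qquad\text{with $w\in K_r(P')$ and $X'_\tau\subseteq Q'_\tau$.}
\end{equation}

Fix $\tau=(\lambda,j)\in I$. Choose $b\in B(\tau)$ that lies in no $B(\tau')$
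with $\tau'\in I\setminus\{\tau\}$, is not the index of a cell of $P'$, and
differs from $j_0$. This is possible, because at most
$(d-1)(g-1)+d+1\leq dg<p$ elements of $B(\tau)$ are excluded.

Row $b$ of the sum over $I$ in~\eqref{eqdecomp} is exactly $X'_\tau$. Let
$X_\tau$ be row $b$ of $v$. Among the vectors that span $V_P$, only those from
chains of type $\tau$ can have a nonempty row $b$. For the chain
$(q,\lambda,j)$, that row is then $\{q\}$. Hence $X_\tau\subseteq Q_\tau$.

It follows that $X_\tau+X'_\tau$ is row $b$ of $w$, and so belongs to $\K_r$.
As a subset of $Q'_\tau$, it has $\lambda$ enabled. By the Letters property,
$(X_\tau+X'_\tau)\lambda\in\K_{r+1}$. Both sets are contained in $\supp(P')$.
Thus both summands of $\alpha_\tau(X_\tau+X'_\tau)$ belong to $K_{r+1}(P')$.

Now let $a=\sum_{\tau\in I}\alpha_\tau(X_\tau)$, which belongs to $A(P)$. By
the above,
\[
v+a=w+\sum_{\tau\in I}\alpha_\tau(X_\tau+X'_\tau)\in K_{r+1}(P').
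\]
All rows of $v$ and of $a$ are contained in $\supp(P)$. Hence
$v+a\in K_{r+1}(P)$, and so $v\in N_{r+1}(P)$.
\end{proof}

Call a linear map $\xi\colon M\to\FF_2$ \emph{$r$-safe for $P$} if
$\xi(\omega)=1$ and $\xi$ vanishes on $N_r(P)$. Safety is preserved when $r$
or $P$ decreases. If $u\in P$ is not the target cell, then
$\alpha_u\in N_0(P)$, so a safe map satisfies $\xi(\alpha_u)=0$.

\begin{lemma}[Extension]\label{extension}
Some map is $T$-safe for $\emptyset$. Moreover, let $P\subseteq P'$,
$|P'|\leq d$ and $r<T$. If $\xi$ is $(r+1)$-safe for $P$, then some map that
is $r$-safe for $P'$ agrees with $\xi$ on $V_P$.
\end{lemma}
\begin{proof}
Row $j_0$ of $\omega$ is $\Sout\notin\K_T$. So $\omega$ lies outside the
subspace $N_T(\emptyset)=K_T(\emptyset)$, which gives the first statement.

For the second, the Elimination Lemma shows that $\xi$ vanishes on
$V_P\cap N_r(P')$. Hence there is a linear map on $V_P+N_r(P')$ that equals
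$\xi$ on $V_P$ and is zero on $N_r(P')$. Extend it to $M$. It takes the value
$1$ at $\omega$, because $\omega\in V_P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
The first statement follows from Lemma~\ref{spoiler}. For the second, let
$\xi$ be $r$-safe for $P$, and consider the translation
\[
(u,f)\mapsto(u,f+\xi|_{V_u})\qquad(u\in P).
\]
By the values of $\xi$ on the constraint vectors, it maps the vertices of
color $u$ in $\G$ bijectively to those in $\HG$. Adding $\xi$ to two maps does
not change whether they agree on a subspace. So the translation is a partial
isomorphism.

Let $Z_r$ consist of the restrictions of size at most $d$ of all such
translations, for all $P$ with $|P|\leq d$ and all $\xi$ that are $r$-safe for
$P$. The sequence $Z_0,\dots,Z_T$ is decreasing and has the Restriction
property. By the Extension Lemma, $\emptyset\in Z_T$.

Finally, let $\theta\in Z_{r+1}$ have size less than $d$, and let it come from
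$\xi$ and $P$. We may assume that $P$ is the set of colors in the domain of
$\theta$, so $|P|<d$. For each cell $u$, the Extension Lemma gives a map
$\xi_u$ that is $r$-safe for $P\cup\{u\}$ and agrees with $\xi$ on $V_P$. Put
$\beta(u,f)=(u,f+\xi_u|_{V_u})$. This is a bijection. For each vertex
$v=(u,f)$, the map $\theta\cup\{(v,\beta(v))\}$ is a restriction of the
translation by $\xi_u$, and so belongs to $Z_r$.
\end{proof}

\section{A counter with a long barrier}\label{seccounter}

We now distribute a counter over $\kappa=2m-1$ tokens. Each token stores a
share of the counter, such that any $m$ shares determine it. Each token also
stores a hash value of the counter, which is updated but never tested. The
hash values ensure that in a short sum of configurations, some configuration
keeps $m$ tokens uncancelled. This excludes the situation of
Example~\ref{exsums}. Those $m$ tokens will admit only the correct letter,
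which excludes the situation of Example~\ref{exletters}.

\subsection{Definition of the system}

Fix positive integers $m$, $\ell$ and $D$, and put $\kappa=2m-1$. Let $F$ be a
prime field with $\kappa<|F|\leq 2\kappa$, and let $\Gamma$ be the set of
polynomials over $F$ of degree less than $m$. We identify $\Gamma$ in an
arbitrary way with the digits $0,\dots,|\Gamma|-1$. A \emph{tape} is a string
$x=x_0\dots x_{\ell-1}\in\Gamma^\ell$. It represents the number
$\sum_a x_a|\Gamma|^a$. For $i\in[\kappa]$, its \emph{$i$th share} is obtained
by evaluating each digit at $i$, as in a Reed--Solomon code:
\[
x|_i=(x_0(i),\dots,x_{\ell-1}(i))\in F^\ell .
\]
Put $N=|F|^\ell$ and $T=|\Gamma|^\ell=N^m$. By interpolation, any $m$ shares
of a uniformly random tape are independent and uniform.

We use the further parameters
\begin{gather*}
e=\lceil\log T\rceil+1,\qquad R=2eD,\qquad L=eR,\\
\Lambda=\bigl(2^{\kappa+3}(L+1)\ell\bigr)^4,\qquad Y=NR\Lambda .
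\end{gather*}
Let $\pi_1,\dots,\pi_L$ be the first $L$ primes. For $i\in[\kappa]$ and
$s\in[L]$, let $h_{i,s}\colon\ZZ_{\pi_s}\to\ZZ_Y$ be a table, to be chosen
later. We apply it to an integer by first reducing modulo $\pi_s$. The $i$th
hash value of $t$ is $\sum_s h_{i,s}(t)$. This is a form of tabulation hashing
with derived keys; compare \cite{TZ}.

\paragraph{The machine}
Our machine has a tape, registers $y_1,\dots,y_\kappa\in\ZZ_Y$, and a
\emph{control state} $(s,a,\rho)$. Here $s\in[L+1]$ and $0\leq a<\ell$. If
$s\leq L$, then $\rho$ is a residue modulo $\pi_s$; if $s=L+1$, it is a carry
bit. We call $(s,a)$ the \emph{stage}. In one step, the machine reads the
digit $\gamma=x_a$ and acts as follows.
\begin{itemize}
\item
Let $s\leq L$. The machine leaves the digit unchanged and computes
$\rho'=\rho+\gamma|\Gamma|^a \bmod \pi_s$. If $a<\ell-1$, it enters
$(s,a+1,\rho')$. Otherwise it adds $h_{i,s}(\rho'+1)-h_{i,s}(\rho')$ to each
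$y_i$. It then enters $(s+1,0,0)$ if $s<L$, and $(L+1,0,1)$ if $s=L$.
\item
Let $s=L+1$. The machine replaces the digit by $\gamma+\rho\bmod|\Gamma|$,
which produces a new carry $\rho'$. It enters $(L+1,a+1,\rho')$ if $a<\ell-1$,
and $(1,0,0)$ otherwise.
\end{itemize}
The control state and the digit read thus determine the next control state,
the digit written, and the amounts added to the registers.

We start the machine in control state $(1,0,0)$, with tape $0$ and
$y_i=\sum_s h_{i,s}(0)$. Its computation divides into passes $t=0,1,\dots$,
each of which visits every stage once. At stage $(s,a)$ of pass $t$,
\begin{equation}\label{eqhash}
y_i=\sum_{s'<s}h_{i,s'}(t+1)+\sum_{s\leq s'\leq L}h_{i,s'}(t).
\end{equation}
If $s\leq L$, the tape at this point represents $t$. If $s=L+1$, it is
obtained from $t$ by adding one, modulo $|\Gamma|^a$, to the number formed by
the lowest $a$ digits. In both cases, the tape at a given stage is an
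injective function of $t$. We stop the machine at the first stage of pass
$T-1$, that is, at time $\nu^*=(T-1)(L+1)\ell>T$.

\paragraph{The token system}
The states are the tuples $(i,z,w,y)$, where $i\in[\kappa]$, $z$ is a control
state, $w\in F^\ell$ and $y\in\ZZ_Y$. The letters are the pairs $(z,\gamma)$
of a control state and a digit.

Let $z=(s,a,\rho)$. The letter $(z,\gamma)$ is defined on exactly those states
$(i,z,w,y)$ that have this control state and satisfy $w_a=\gamma(i)$. Suppose
that the machine, reading $\gamma$ in $z$, writes $\gamma'$, enters $z'$, and
adds $\delta_i$ to $y_i$. Then the letter maps $(i,z,w,y)$ to
$(i,z',w',y+\delta_i)$, where $w'$ is $w$ with $w_a$ replaced by $\gamma'(i)$.

If at time $\nu$ the machine has control state $z$, tape $x$ and registers
$y_i$, we define the \emph{configuration}
\[
C_\nu=\{(i,z,x|_i,y_i)\mid i\in[\kappa]\}.
\]
Let $\lambda_\nu$ be the letter formed by $z$ and the digit being read. Then
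$\lambda_\nu$ is enabled on $C_\nu$, and $C_\nu\lambda_\nu=C_{\nu+1}$ for
$\nu<\nu^*$. We put $\Sin=C_0$ and $\Sout=C_{\nu^*}$, so that the
configurations form a run of width $\kappa$.

\subsection{Barrier theorem}

\begin{theorem}[Barrier Theorem]\label{barrier}
The tables can be chosen so that the token system has a $(D,N^m)$-barrier. For
fixed $m$, the system has $O(D^3\ell^7)$ letters and $O(N^2D^8\ell^{20})$
transitions.
\end{theorem}

Let $U\subseteq\{0,\dots,\nu^*\}$. We call $\nu\in U$ \emph{exposed in $U$} if
at least $m$ states of $C_\nu$ belong to no $C_{\nu'}$ with
$\nu'\in U\setminus\{\nu\}$.

\begin{lemma}[Expansion]\label{expansion}
The tables can be chosen so that every $U$ with $1\leq|U|\leq R$ has more than
$|U|/e$ exposed elements.
\end{lemma}
\begin{proof}
Configurations at different stages are disjoint. So it suffices to prove the
statement for sets $U$ whose elements all have the same stage. Choose all
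table entries independently and uniformly. Fix a stage and a number
$r\in[R]$. We bound the probability that some $r$-element set at this stage is
\emph{bad}, meaning that it has at most $r/e$ exposed elements.

First consider distinct passes $t_1,\dots,t_r$. The difference of any two has
absolute value less than $T$, and so has fewer than $e$ prime divisors. Since
$L=eR$, for each $c\in[r]$ there is an $s'\in[L]$ such that $t_c$ differs
modulo $\pi_{s'}$ from all the other passes. The entry of $h_{i,s'}$ used
for $t_c$ in~\eqref{eqhash} is then used for none of the others. Hence the
$\kappa r$ register values of these passes, at our stage, are independent and
uniform.

Next let $U$ be bad. An element that is not exposed shares at least
$\kappa-(m-1)=m$ of its states with other elements of $U$. Mark exactly $m$
shared states for each such element, which gives at least $mr(1-1/e)$ marks.
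Order $U$ uniformly at random. Each marked state occurs in an earlier
configuration with probability at least $1/2$. So there are an enumeration
$\nu_1,\dots,\nu_r$ of $U$ and sets $I_1,\dots,I_r\subseteq[\kappa]$ with
\begin{equation}\label{eqpattern}
|I_c|\leq m\quad\text{for all $c$},\qquad
\sum_{c}|I_c|\geq\frac{mr}{2}\Bigl(1-\frac1e\Bigr),
\end{equation}
for which the following event occurs:
\begin{quote}
for all $c\in[r]$ and $i\in I_c$, the pair $(x|_i,y_i)$ of the $c$th
configuration equals the pair $(x|_i,y_i)$ of an earlier one.
\end{quote}

Fix $I_1,\dots,I_r$ satisfying~\eqref{eqpattern}. At our stage, distinct
passes have distinct tapes and independent uniform registers. So the expected
number of sequences of distinct times $\nu_1,\dots,\nu_r$ for which the event
occurs is at most $T^r\mu$, where $\mu$ is the probability of the event when
all $r$ tapes and all registers are independent and uniform.

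In that experiment, condition on the first $c-1$ tapes and their registers.
Since $|I_c|\leq m$, the $c$th pairs $(x|_i,y_i)$ with $i\in I_c$ are
independent and uniform on a set of size $NY$. Each equals an earlier one with
probability at most $r/(NY)\leq 1/(N^2\Lambda)$. Using $N^m=T$,
$T^{1/e}\leq 2$ and $e\geq 2$, we obtain
\[
T^r\mu\leq T^r\,(N^2\Lambda)^{-mr(1-1/e)/2}
=T^{r/e}\,\Lambda^{-mr(1-1/e)/2}
\leq 2^r\Lambda^{-r/4}.
\]

There are at most $2^{\kappa r}$ choices for $I_1,\dots,I_r$. So a bad
$r$-element set exists at our stage with probability at most
\[
\bigl(2^{\kappa+1}\Lambda^{-1/4}\bigr)^r=\bigl(4(L+1)\ell\bigr)^{-r}.
\]
The sum of these bounds over all $r\geq 1$ and all $(L+1)\ell$ stages is at
most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{barrier}]
Choose the tables as in the Expansion Lemma, and write
$C_U=\sum_{\nu\in U}C_\nu$. Each exposed element of $U$ contributes at least
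$m$ states of its own to $C_U$. Hence
\begin{equation}\label{eqweight}
|C_U|>|U|/e\qquad\text{whenever $1\leq|U|\leq R$.}
\end{equation}
For $0\leq r\leq T$, define
\[
\K_r=\{C_U\mid U\subseteq\{0,\dots,r\},\ |U|\leq R/2\}.
\]

For the Ends property, clearly $\emptyset,C_0\in\K_0$. Suppose that
$C_{\nu^*}=C_U$ with $U\subseteq\{0,\dots,T\}$ and $|U|\leq R/2$. Since
$\nu^*>T$, we get $C_{U\cup\{\nu^*\}}=\emptyset$, which
contradicts~\eqref{eqweight}.

For the Sums property, let $U,U'\subseteq\{0,\dots,r\}$ have size at most
$R/2$, and let $|C_U\cup C_{U'}|\leq D$. Then $|U+U'|\leq R$ and
$|C_{U+U'}|\leq D$. By~\eqref{eqweight}, $|U+U'|\leq eD=R/2$. So
$C_U+C_{U'}=C_{U+U'}$ belongs to $\K_r$.

For the Letters property, let $U\subseteq\{0,\dots,r\}$ have size at most
$R/2$, with $r<T$, and let $\lambda=(z,\gamma)$ be enabled on $C_U$. Put
$U'=\{\nu\in U\mid\lambda_\nu\neq\lambda\}$. Since $\lambda$ is enabled on
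$C_\nu$ for all $\nu\in U\setminus U'$, it is enabled on
$C_{U'}=C_U+C_{U\setminus U'}$.

Suppose that $U'\neq\emptyset$, and let $\nu$ be exposed in $U'$. Then
$\lambda$ is defined on $m$ states of $C_\nu$. So $z$ is the control state at
time $\nu$, and $\gamma$ agrees at $m$ points with the digit read at that
time. Both are polynomials of degree less than $m$, so they are equal. Thus
$\lambda=\lambda_\nu$, which contradicts $\nu\in U'$. Hence $U'=\emptyset$,
and by linearity
\[
C_U\lambda=\sum_{\nu\in U}C_{\nu+1}\in\K_{r+1}.
\]

It remains to count. For fixed $m$ we have $e=O(\ell)$, $R=O(D\ell)$ and
$L=O(D\ell^2)$. Hence $\Lambda=O(D^4\ell^{12})$ and $Y=O(ND^5\ell^{13})$.
Since $\pi_L=O(L^2)$, there are $O(L^3\ell)=O(D^3\ell^7)$ control states. Each
accounts for $|\Gamma|$ letters and at most $\kappa NY|\Gamma|$ transitions.
\end{proof}

\section{Trade-offs for graphs, proofs and circuits}\label{sectradeoffs}

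\subsection{Variables against rank}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $m=\lceil k/2\rceil$, so that $\kappa=2m-1\leq k$. Put
$D=2d+2\kappa\leq 4d$. Let $\ell$ be the least positive integer for which
$N=|F|^\ell$ satisfies $N^2\geq n/(d\log n)^{24}$. Then $\ell\leq\log n$ and
$N^2\leq|F|^2n/(d\log n)^{24}$. Moreover, $T=N^m$ is at least the
bound~\eqref{eqmain}.

Apply the Transfer Theorem to the system given by the Barrier Theorem. We
obtain colored graphs that are distinguished in $\FO^{k+1}$ and satisfy
$\G\bisim dT\HG$. By~\eqref{eqsize}, their number of vertices is
\begin{equation}\label{eqcount}
O(N^2d^{11}\log^{23}n)=O(n/\log n),
\end{equation}
where the constants depend only on $k$. For $n$ large in terms of $k$,
Lemma~\ref{uncolor} turns them into uncolored graphs with exactly $n$
vertices. The Invariance Lemma completes the proof.
\end{proof}

In terms of the algorithm, this answers the question of \cite{GLNS}.

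\begin{corol}
Let $k\geq 2$ and $0<\varepsilon\leq 1/2$. For all large $n$, there are two
graphs with $n$ vertices that $k$-WL distinguishes, but that $k'$-WL does not
distinguish within $n^{(1-\varepsilon)k/4}$ rounds for any $k'$ with
$k\leq k'\leq n^{\varepsilon/25}$.
\end{corol}
\begin{proof}
Apply Theorem~\ref{main} with $d=\lfloor n^{\varepsilon/25}\rfloor+1$. For
large $n$ we have $(d\log n)^{24}\leq n^{0.97\varepsilon}$, and so the
bound~\eqref{eqmain} exceeds $n^{(1-\varepsilon)k/4}+d$. Now use
Proposition~\ref{propwl}.
\end{proof}

\subsection{Width against depth in resolution}

The \emph{width} of a resolution refutation is the largest number of literals
in any of its clauses. Its \emph{depth} is the length of a longest path from
the empty clause to an initial clause. Every unsatisfiable formula with $n$
variables has a refutation of depth at most $n$.

\begin{theorem}\label{resolution}
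Let $k\geq 2$, let $n$ be large in terms of $k$, and let $d>k$ satisfy
$(d\log n)^{24}\leq n$. There is a 3-CNF formula with at most $n$ variables
and at most $n$ clauses that has a refutation of width at most $3k$, while
every refutation of width less than $d$ has depth at least the
bound~\eqref{eqmain}.
\end{theorem}
\begin{proof}
Take the cells from the proof of Theorem~\ref{main}. Introduce a variable
$X_v$ for each vector $v$ that lies in some $V_u$. For each cell $u$, impose
the equations
\[
X_v+X_{v'}=X_{v+v'}\qquad(v,v'\in V_u).
\]
Also impose $X_\omega=1$, and $X_{\alpha_u}=0$ for every cell $u$ other than
the target cell. Each equation is expressed by at most four clauses of at most
three literals. By~\eqref{eqcount}, there are $O(n/\log n)$ variables and
clauses.

For the upper bound, we go through the sets $\{q_1,\dots,q_\kappa\}$ of the
run in order, and derive $\sum_iX_{j\otimes q_i}=0$ for all $j\in W$. At
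$\Sin$ this follows from the source cell $j$, using the variables for the
partial sums of $j\otimes\Sin$. For a step with letter $\lambda$, fix $j$. The
sum cells $(q_i,\lambda,j,s)$ yield $\sum_iX_{B^s\otimes q_i}=0$ for
$s=1,\dots,p$ in turn. The link cells then yield
$\sum_iX_{j\otimes q_i\lambda}=0$. At $\Sout$, the target cell gives a
contradiction. Each of these implications involves at most $3\kappa$
variables. Since resolution is implicationally complete, each can be carried
out in width $3\kappa\leq 3k$.

For the lower bound we use the usual adversary argument; compare \cite{AD}.
Suppose that a refutation has width less than $d$ and depth less than $T$. We
walk from the empty clause to an initial clause. After $a$ steps, at a clause
$C$, we maintain
\begin{itemize}
\item a set $P$ of at most $|C|$ cells, such that for each variable $X_v$ of
$C$ some $u\in P$ has $v\in V_u$; and
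\item a map $\xi$ that is $(T-a)$-safe for $P$, such that the assignment
$X_v\mapsto\xi(v)$ falsifies $C$.
\end{itemize}
The Extension Lemma provides the starting point. If $C$ was obtained by
resolving on $X_v$, add to $P$ a cell whose space contains $v$, and apply the
Extension Lemma. The new map still falsifies $C$, so it falsifies one of the
two premises. Move to that premise and discard the cells no longer needed.

We arrive at an initial clause with $a<T$. Add to $P$ the cell that gave rise
to this clause, and apply the Extension Lemma once more. The resulting map
falsifies the clause. But it is linear and has the required value on the
constraint vector of that cell, so it satisfies all equations of the cell.
This is a contradiction.
\end{proof}

\subsection{Size against depth for monotone circuits}

Our last corollary, and nothing else in this paper, depends on the lifting
theorem of Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS}, in the form that
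also tracks depth \cite{FPR,RFJNP,GMRS}. It provides an absolute constant $c$
with the following property. For every unsatisfiable 3-CNF formula with at
most $n$ variables, where $n\geq 2$, there is a monotone Boolean function $f$
with at most $n^c$ inputs such that, for all $w,\delta\geq 1$:
\begin{itemize}
\item
if the formula has a refutation of width $w$, then $f$ has a monotone circuit
of size at most $n^{cw}$;
\item
if $f$ has a monotone circuit of size at most $n^w$ and depth at most
$\delta$, then the formula has a refutation of width at most $cw$ and depth at
most $cw\delta$.
\end{itemize}

\begin{corol}
There is an $\eta>0$ such that for every constant $C$ there is a family of
monotone functions of $N$ inputs with the following two properties. The
functions have monotone circuits of size polynomial in $N$. For large $N$,
every monotone circuit for them of depth at most $N^C$ has size greater than
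$2^{N^\eta}$.
\end{corol}
\begin{proof}
Let $\eta=1/(60c)$, and fix $k>8(cC+1)$. Apply Theorem~\ref{resolution} with
$d=\lfloor n^{1/50}\rfloor$. For large $n$ we have
$(d\log n)^{24}\leq\sqrt n$, so refutations of width less than $d$ have depth
at least $n^{k/8}$.

Pad the lifted function to $N=\lfloor n^c\rfloor$ inputs. It has a monotone
circuit of size at most $n^{3ck}$. Suppose that it also has one of size at
most $2^{N^\eta}$ and depth at most $N^C$. Taking $w=\lceil n^{1/60}\rceil$,
we obtain a refutation of width at most $cw<d$ and depth at most
$cwN^C\leq n^{cC+1}<n^{k/8}$. This is a contradiction.
\end{proof}

\section{Concluding remarks}\label{secconclusion}

For graphs distinguished with $k+1$ variables, the worst-case rank remains
$n^{\Theta(k)}$ however large a constant number of variables is allowed. For a
large number of variables, the exponent lies between $\lceil k/2\rceil/2$ and
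$\lfloor k/2\rfloor+1$, and its exact value is open. Our construction loses
one factor of two because a token stores a hash value about as long as its
share. It loses another because $m$ of the $2m-1$ shares must determine the
counter. The Transfer Theorem does not depend on these choices, so a smaller
token system with an equally long barrier would improve the bound at once.

Small dimensions deserve separate attention. For fixed $d$, our bound is
superlinear from $k=5$ on, and it exceeds $n^2$, the size of the adjacency
matrix, from $k=9$ on. We do not know whether graphs distinguished by 3-WL or
4-WL can always be distinguished in a nearly linear number of rounds in some
fixed higher dimension.

Finally, we have not optimized the constant $24$. It would be interesting to
know whether rank $n^{\Omega(k)}$ can still be necessary on graphs when
$n^{1-\varepsilon}$ variables are available. The hash tables are the only part
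of the construction that is not explicit, and an explicit choice would also be
of interest.

\end{document}
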